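\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\df}{def}

\begin{document}

\title[Rational curves and rational surfaces]{Rational Curves and
Rational Surfaces on General Hypersurfaces of Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^n$ be a very general complex hypersurface of degree
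$d$, with $n$ large. When $X$ is Calabi--Yau, we prove the higher
dimensional Clemens conjecture for all degrees $e\leq\exp(cn)$: the
scheme of smooth rational curves of degree $e$ on $X$ is smooth and
irreducible of dimension $n-4$. In every degree, the excess dimension is
at most $e\exp(-cn)$. For all $d\geq C\sqrt n$ we prove that every
rational surface in $X$, of any degree, and every unirational
parametrization of $X$, has a base point of multiplicity greater than
$\exp(c\min(d,n)^2/n)$. Here $c,C>0$ are absolute constants.

The main tools are:
\begin{enumerate}
\item An inequality for the Hilbert functions of curves and surfaces in
$X$ which are swept out by rational curves.
\item Castelnuovo theory.
\item A criterion for a rational curve with many moduli to impose
independent conditions on hypersurfaces.
\end{enumerate}
\end{abstract}

\maketitle

\section{Summary}

\subsection{Brief Summary}

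We work over $\CC$. For a hypersurface $X\subset\PP^n$ of degree $d$,
let $R_e(X)$ be the Hilbert scheme of smooth rational curves of degree
$e$ in $X$. Its expected dimension is
\[
\chi=(n+1-d)e+n-4 .
\]
Harris, Roth and Starr \cite{HRS} showed that $R_e(X)$ is an integral
local complete intersection of dimension $\chi$ when $X$ is general and
$d<\frac{n+1}{2}$. Here there is no upper bound on $d$. Throughout the
paper we assume
\begin{equation}\label{eq-range}
n+1\geq7000,\qquad d^2\geq7000(n+1),
\end{equation}
and we put
\[
j=\left\lfloor\frac{\min(d,n+1)^2}{1000(n+1)}\right\rfloor,
\qquad E=16^{\,j}.
\]
So $E$ is exponential in $n$ when $d$ is comparable to $n$. The
constants have not been optimized.

\begin{thm}\label{thm-curves}
Let $X$ be general and let $1\leq e\leq E$.
\begin{enumerate}
\item Every family of rational curves of degree $e$ on $X$, singular or
not, has dimension at most $\chi$. If $\chi<0$ there are no such curves.
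\item If $\chi\geq0$, then $R_e(X)$ is a nonempty, reduced, local
complete intersection scheme of pure dimension $\chi$. It is irreducible
if $\chi>0$, and it is smooth if $d\geq n+1$.
\end{enumerate}
\end{thm}

The case of most interest is $d=n+1$. There we also obtain a bound in
all degrees.

\begin{thm}\label{thm-cy}
Let $X\subset\PP^n$ be very general of degree $n+1$. For $e\leq E$ the
scheme $R_e(X)$ is smooth and irreducible of dimension $n-4$. For every
$e\geq1$, every family of rational curves of degree $e$ on $X$ has
dimension less than $n-4+2n^2e/E$.
\end{thm}

The next theorem places no bound on the degree of the surface.

\begin{thm}\label{thm-surf}
Let $X$ be very general.
\begin{enumerate}
\item If a family of rational curves of degree $e$, parametrized by an
irreducible curve of gonality $\gamma$, sweeps out a surface in $X$,
then $\gamma e>E$. In particular, for $e\leq E$ every rational map
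$\PP^1\dashrightarrow R_e(X)$ is constant.
\item Let $\Sigma$ be $\PP^2$ or a Hirzebruch surface, and let
$f:\Sigma\dashrightarrow X$ be birational onto its image. Then the
moving linear system which defines $f$ has a base point of multiplicity
greater than $E$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor-uni}
Let $X$ be very general. If $\varphi:\PP^{n-1}\dashrightarrow X$ is
dominant, then its moving linear system has multiplicity greater than
$E$ along some subvariety of codimension two. In particular $\varphi$ is
not given by forms of degree at most $E$.
\end{cor}

In Theorem \ref{thm-surf} the lower bound on $d$ has the right order of
magnitude, because $X$ contains planes for $d$ up to about $\sqrt{6n}$.

The proofs rest on the following observation. A subvariety of a very
general hypersurface must follow every deformation of the hypersurface.
If its degree is less than exponential, it satisfies so many equations
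of low degree that it has few deformations. For subvarieties swept out
by rational curves, these two facts are compatible only when the
subvariety is a curve with nearly maximal Hilbert function.

\subsection{Detailed Summary}

In Section \ref{sec-eq} we turn this observation into an inequality,
Theorem \ref{thm-key}. The equations of low degree are allowed to have
coefficients in an auxiliary space of functions, which we call a twist.
Twists are what let us treat surfaces of unbounded degree.

In Section \ref{sec-surf} we show that the Hilbert function of a surface
grows too quickly to satisfy the inequality. Under the hypotheses which
Theorem \ref{thm-surf} excludes, Castelnuovo's genus bound and a
dimension count produce a twist to which the inequality applies.

For a curve, the inequality says that the Hilbert function is nearly
maximal. In Section \ref{sec-hilb} we show that the remaining deficiency
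is supported on a short divisor, and that it costs the curve more moduli
than it saves in conditions on $X$. So the generic curve in each
component imposes independent conditions on forms of degree $d$. The
same argument applies to pairs of curves, and this gives irreducibility.
Theorem \ref{thm-curves} is proved in Section \ref{sec-comp}. In Section
\ref{sec-cy} we combine the results on curves and surfaces with
bend-and-break to prove Theorem \ref{thm-cy}.

The range in \cite{HRS} was extended by Beheshti and Kumar \cite{BK},
and then to $d\leq n-2$ by Riedl and Yang \cite{RY1}. These results hold
in all degrees $e$. They depend on breaking curves into lines, which is
not possible on a Calabi--Yau hypersurface. There the expected dimension
statement is the conjecture of Clemens \cite{C2} for $n=4$; see Voisin
\cite{V2} for higher dimensions. For the quintic threefold, finiteness
of smooth rational curves has been proved for $e\leq12$
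\cite{Ka,JK,Co,BF}. For arbitrary $n$ and $d$, Furukawa \cite{F} treated
$e\leq d+2$. In large dimension Theorem \ref{thm-curves} replaces this
linear range by an exponential one.

It is expected that a very general Fano hypersurface of large degree is
not swept out by rational surfaces, and so is not unirational. Beheshti
and Starr \cite{BS} excluded certain families of surfaces in index one.
Rational curves in $R_e(X)$ were excluded for $e=1$ by Riedl and Yang
\cite{RY2}, and for small $e$ by Beheshti and Riedl \cite{BR1}. The
closest result to Theorem \ref{thm-surf}(2) is \cite{BR2}, which
excludes morphisms from any fixed family of rational surfaces when $n$
is large and $d$ is close enough to $n$.

The use of all first order deformations of $X$ goes back to Clemens, Ein
and Voisin \cite{C1,Ein,V1}. The reduction of Clemens' conjecture to
Hilbert functions is the strategy of \cite{Ka,JK,F}. Our auxiliary
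equations come from the usual count in Siegel's lemma. Lemma
\ref{lem-cond} is a form of Sylvester's theory of binary forms, and the
chain of derivatives in Theorem \ref{thm-normal} is modelled on the
proof of the Schwartz--Zippel lemma.

We do not prove Clemens' conjecture in all degrees, nor that $X$ fails
to be unirational, and we say nothing about small $n$. The preprints
\cite{W,M} announce stronger statements on rational curves and on
unirationality, the second contrary to the expectation above. We do not
use them, and we treat both problems as open.

\subsection{Notation}

Put $N=n+1$, $m=\min(d,N)$ and $k=\lfloor m/14\rfloor$. By
\eqref{eq-range} we have $j\geq7$. Also $m\geq1000j$ and $k\geq71j$, so
\begin{equation}\label{eq-num}
\binom{j+k}{j}\geq72^j,\qquad d-7k\geq\frac m2,\qquad
65(j+1)^3E<72^j .
\end{equation}
The space of forms of degree $i$ in $x_0,\dots,x_n$ is $S_i$. The
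product of two vector spaces of functions is the span of the products of
their elements.

From now on $X=\{F=0\}$, where the coefficients of $F\in S_d$ are
algebraically independent over $\QQ$. A very general hypersurface has
such an equation. The assertions of Theorem \ref{thm-curves} are
constructible conditions on $F$ defined over $\QQ$, so this case implies
them for general $X$.

Derivations of the field $\CC$ act on polynomials through their
coefficients. If $k_0\subset\CC$ is a subfield and $z$ is a finite tuple
of complex numbers, then $\{Dz: D\in\Der(\CC/k_0)\}$ is a complex vector
space of dimension $\trdeg_{k_0}k_0(z)$. In particular every element of
$S_d$ is $DF$ for some $D\in\Der(\CC/\QQ)$.

\section{Equations of Low Degree}\label{sec-eq}

\begin{defn}\label{def-fam}
Let $B$ be a point or a smooth connected affine curve. Let
$Y=B\times\AAA^1$, with coordinate $t$ on $\AAA^1$. A \emph{family of
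degree $e\geq1$} is a tuple $f=(f_0,\dots,f_n)\in\OO(B)[t]^N$ with
$F(f)=0$, such that for each $b\in B$ the polynomials $f_{i,b}\in\CC[t]$
have no common zero and have maximal degree $e$.

A \emph{twist} is either $U=\CC$ or a space
\[
U=\langle s^at^{a'}:0\leq a\leq\alpha,\ 0\leq a'\leq\alpha'\rangle
\subset\OO(Y),
\]
where $s\in\OO(B)$ is nonconstant and $\alpha'\leq e/2$. A point
$b\in B$ is \emph{admissible} if $U=\CC$ or $s(b)\in\QQ$.
\end{defn}

The admissible points are Zariski dense in $B$. Let
$R_i=\{P(f):P\in S_i\}\subset\OO(Y)$. For $\ell\in S_1$ let $Y_\ell$ be
the zero set of $\ell(f)$. For a finite dimensional $W\subset\OO(Y)$,
let $\tau(W)$ be the dimension of the restriction of $W$ to $Y_\ell$ for
general $\ell$. Since $\ell(f)UR_{i-1}$ restricts to zero,
\begin{equation}\label{eq-growth}
\dim UR_i\geq\dim UR_{i-1}+\tau(UR_i).
\end{equation}
The goal of this section is the following inequality.

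\begin{thm}\label{thm-key}
If $\dim UR_j<72^j\dim U$, then
\[
\dim UR_{d-7k}\leq3N\,\tau(U^2R_j).
\]
\end{thm}

We need two lemmas. An element $G$ of $U\otimes S_i$ has a value
$G(f)\in UR_i$, and a gradient $\nabla G$ with respect to
$x_0,\dots,x_n$.

\begin{lem}\label{lem-eqs}
If $\dim UR_j<72^j\dim U$, then there are
$G_1,\dots,G_q\in U\otimes S_j$, with $N-k\leq q\leq N$, such that
$G_i(f)=0$ and the vectors $\nabla G_i(f)$ are linearly independent on a
dense open subset of $Y$.
\end{lem}

\begin{proof}
Choose a maximal set $I$ of variables such that $G\mapsto G(f)$ is
injective on $U\otimes\CC[I]_j$. It is not empty. The hypothesis and
\eqref{eq-num} give $\#I\leq k$.

For each variable $x\notin I$, choose a nonzero homogeneous
$G_x\in U\otimes\CC[I,x]$ of least degree with $G_x(f)=0$. Its degree is
at most $j$. It involves $x$, since otherwise its product with a power
of a variable in $I$ would contradict the choice of $I$. By minimality
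$(\partial G_x/\partial x)(f)\neq0$. Multiply $G_x$ by a power of a
variable in $I$ to make its degree $j$. The Jacobian matrix of the $G_x$
with respect to the variables outside $I$ is diagonal, and its diagonal
entries do not vanish identically on $Y$.
\end{proof}

\begin{lem}\label{lem-exp}
Let $p,p'\in\CC[t]$ be coprime of degree $e$, let $W\subset\CC[t]$ be
finite dimensional, and let $c\geq0$ be an integer. Suppose that for
infinitely many $z\in\CC$ the space $W$ contains a nonzero multiple of
$(p-zp')^c$. Then $\dim(W\cdot\CC[t]_{\leq e})\geq(c+1)e$.
\end{lem}

\begin{proof}
Regard $z$ as an indeterminate. Then $g=p-zp'$ is irreducible of degree
$e$ in $\CC(z)[t]$. The hypothesis says that a matrix with entries in
$\CC(z)$ has a kernel at infinitely many values of $z$. So
$W\otimes\CC(z)$ contains a nonzero element $w$ whose $g$-adic order is
some $c'\geq c$. The operator $\partial_z$ preserves $W\otimes\CC(z)$,
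and $\partial_zg=-p'$ is prime to $g$. Hence $\partial_z^aw$ has order
exactly $c'-a$ for $0\leq a\leq c'$. Therefore the elements
$t^i\partial_z^aw$ with $0\leq i<e$ and $0\leq a\leq c'$ are linearly
independent over $\CC(z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-key}]
Take $G_1,\dots,G_q$ from Lemma \ref{lem-eqs}, and take general linear
forms $\ell_1,\ell_2,\ell_3$. For $b$ in a dense open set
$B^\circ\subset B$, the polynomial $(\ell_1\ell_2\ell_3)(f_b)$ has $3e$
distinct zeros, and the $\nabla G_i(f)$ are independent at each of them.

Let $\mc D=U\otimes_\CC\Der(\CC/\QQ)$. Derivations act on $U\otimes S_j$
with the monomial basis of $U$ held fixed. For
$\xi=\sum u_a\otimes D_a$ in $\mc D$, and for $G$ equal to $F$ or to one
of the $G_i$, put
\[
\xi(G)=\sum u_a\,(D_aG)(f).
\]
The linear map $\xi\mapsto\xi(F)$ has image $UR_d$, while
$\xi(G_i)\in U^2R_j$. Let $\mc D'$ consist of those $\xi$ for which
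every $\xi(G_i)$ vanishes on $Y_{\ell_1}\cup Y_{\ell_2}\cup Y_{\ell_3}$.
Then
\[
W=\{\xi(F):\xi\in\mc D'\}
\]
has codimension at most $3N\tau(U^2R_j)$ in $UR_d$.

We claim that for admissible $b\in B^\circ$, the restriction
$W_b\subset\CC[t]$ of $W$ to the fiber over $b$ satisfies
\begin{equation}\label{eq-small}
\dim(W_b\cdot\CC[t]_{\leq e})\leq7ke .
\end{equation}
On this fiber the monomials of $U$ have rational coefficients. So
applying $D_a$ to the identity $G(f)_b=0$ gives
\[
\xi(G)_b=-A_\xi\cdot\nabla G(f)_b,\qquad
A_\xi=\sum u_{a,b}\,D_a(f_b)\in\CC[t]^N .
\]
The entries of $A_\xi$ have degree at most $3e/2$. Let
$\mc A=\{A_\xi:\xi\in\mc D'\}$, and let $r$ be its rank over $\CC(t)$.
At each of the $3e$ zeros above, the values of $\mc A$ are orthogonal to
all the $\nabla G_i(f)$, so they span a space of dimension at most $k$.
A nonzero $r\times r$ minor formed from elements of $\mc A$ therefore
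vanishes to order at least $r-k$ at each of these points. Its degree is
at most $3er/2$, so $r\leq2k$. Projection to $r$ suitable coordinates is
injective on $\mc A\cdot\CC[t]_{\leq e}$. So this space has dimension at
most $2k(5e/2+1)\leq7ke$. Pairing with $\nabla F(f)_b$ maps it onto
$W_b\cdot\CC[t]_{\leq e}$. This proves \eqref{eq-small}.

Now suppose that the theorem is false. Then for each $z\in\CC$ there is
a nonzero element
\[
w_z\in W\cap(\ell_1-z\ell_2)(f)^{7k}\,UR_{d-7k}.
\]
The space $W$ restricts injectively to the union of the fibers over
finitely many admissible points of $B^\circ$. On one of these fibers
infinitely many of the $w_z$ are nonzero. Lemma \ref{lem-exp} with
$c=7k$ now contradicts \eqref{eq-small}.
\end{proof}

\section{Rational Surfaces}\label{sec-surf}

In this section $f$ is a family whose image in $X$ is a surface. Let
$\wt Y$ be a smooth projective model of $Y$ on which $f$ is a morphism.
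Let $H$ be the pullback of the hyperplane class, represented by a
divisor with $R_1\subset H^0(\wt Y,H)$. Put $\delta=H^2>0$.

\begin{prop}\label{prop-surf}
Let $U$ be a twist. Suppose that $U\subset H^0(\wt Y,\Lambda_0)$ for a
divisor $\Lambda_0$ with $\Lambda_0\cdot H\leq\delta$. Then
$\dim UR_j\geq72^j\dim U$. In particular $\dim R_j\geq72^j$.
\end{prop}

\begin{proof}
A general $\ell$ defines a smooth irreducible curve $\Gamma\in|H|$,
birational to $Y_\ell$. Two more general linear forms give a function
$z=\ell'(f)/\ell''(f)$, and so a finite map $\pi:\Gamma\to\PP^1$ with
$\pi^*\OO(1)\cong\OO_\Gamma(H)$. Let $V\subset\CC(\Gamma)$ be the
restriction of $UR_j$, and let $r\geq1$ be its rank over $\CC(z)$.

The elements of $V$ are sections of $\mc L=\OO_\Gamma(jH+\Lambda_0)$,
which has degree at most $(j+1)\delta$. So $(\pi_*\mc L)(-j-2)$ has no
sections. The subsheaf of $\pi_*\mc L$ generated by $V$ is therefore a
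sum of $r$ line bundles of degree at most $j+1$. Hence
$\tau(UR_j)\leq(j+2)r$. Since $U^2$ is a sum of four monomial multiples
of $U$,
\[
3N\tau(U^2R_j)\leq12N(j+2)r .
\]

On the other hand, the restriction of $UR_{j+i}$ contains
$\ell''(f)^iz^aV$ for $0\leq a\leq i$. So $\tau(UR_{j+i})\geq(i+1)r$. By
\eqref{eq-growth} and \eqref{eq-num},
\[
\dim UR_{d-7k}\geq\tfrac12(d-7k-j)^2r\geq0.12\,m^2r\geq120Njr .
\]
Thus the conclusion of Theorem \ref{thm-key} fails, and so does its
hypothesis.
\end{proof}

Suppose in addition that $|\Lambda_0|$ is base point free, and put
$\Theta=jH+\Lambda_0$. The Hodge index theorem gives
$\Theta^2\leq(\Theta\cdot H)^2/\delta\leq(j+1)^2\delta$. The image of
$|\Theta|$ is a nondegenerate surface of degree at most $\Theta^2$.
Therefore
\begin{equation}\label{eq-theta}
72^j\dim U\leq h^0(\Theta)\leq\Theta^2+2\leq(j+1)^2\delta+2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-surf}(1)]
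Normalize the family, shrink the base and apply Tsen's theorem. This
gives a family of degree $e$ in the sense of Definition \ref{def-fam},
with a function $s$ of degree $\gamma$ on the base. Choose $\wt Y$ so
that $s$ is a morphism to $\PP^1$. Its fiber $\Phi$ over $\infty$
satisfies $\Phi\cdot H=\gamma e$. Take
\[
\alpha=\lfloor\delta/(\gamma e)\rfloor,\qquad\alpha'=0,\qquad
\Lambda_0=\alpha\Phi .
\]
Then $\Lambda_0\cdot H\leq\delta<\gamma e\dim U$. So \eqref{eq-theta}
gives $72^j\leq(j+1)^2\gamma e+2$, and $\gamma e>E$ by \eqref{eq-num}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-surf}(2)]
After blowing up a general point of $\PP^2$, we may assume that
$\Sigma=\FF_r$. Let $\Phi$ be the class of a fiber, and let $\sigma$ be
the class of a section with $\sigma^2=r$. The moving system has class
$\Lambda=e\sigma+a\Phi$ with $e\geq1$ and $a\geq0$. Put
$w=\Lambda\cdot\sigma=re+a\geq1$. Then
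\[
ew\leq\Lambda^2\leq2ew,\qquad
-K_\Sigma\cdot\Lambda=w+a+2e\leq2(e+w).
\]
Let $\wt Y\to\Sigma$ be obtained by blowing up the base points,
including the infinitely near ones, and let $\mu_i$ be their
multiplicities. Thus $\sum\mu_i^2=\Lambda^2-\delta$. Suppose that the
assertion is false. Multiplicities do not increase under blowing up, so
$\mu_i\leq E$ for all $i$.

Take standard affine coordinates $s,t$ on $\Sigma$, with polar divisors
of classes $\Phi$ and $\sigma$. Over an open subset of the $s$-line, $f$
is a family of degree $e$. Put $\varepsilon=\delta/\Lambda^2\leq1$, and
take
\[
\alpha=\lfloor\varepsilon w/2\rfloor,\qquad
\alpha'=\lfloor\varepsilon e/2\rfloor,\qquad
\Lambda_0=\alpha'\sigma+\alpha\Phi .
\]
Then $\Lambda_0\cdot H=\alpha'w+\alpha e\leq\varepsilon ew\leq\delta$,
so \eqref{eq-theta} applies. Moreover
\[
\delta\leq2\varepsilon ew,\qquad
\dim U\geq\max\left(\frac{\varepsilon e}{2},\ \frac{\varepsilon w}{2},\
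\frac{\varepsilon^2ew}{4}\right).
\]

First suppose that $\min(e,w)\leq20E$. Then $\delta\leq80E\dim U$. So
\eqref{eq-theta} gives $72^j\leq80(j+1)^2E+2$, which contradicts
\eqref{eq-num}.

Next suppose that $\min(e,w)>20E$, so that $e+w<ew/(10E)$. Let $g$ be
the genus of a general member of $|\Theta|$. We have
$\Theta^2\geq j^2\delta$ and $-K_\Sigma\cdot\Lambda_0\leq2(e+w)$. Also
$\sum\mu_i\geq(\Lambda^2-\delta)/E$. By adjunction,
\begin{align*}
2g-2&=\Theta^2+K_\Sigma\cdot(j\Lambda+\Lambda_0)+j\sum\mu_i\\
&\geq\frac{j\Lambda^2}{E}-2(j+1)(e+w)\geq\frac{jew}{2E}.
\end{align*}
Since $f$ is birational onto its image, so is the morphism given by
$|\Theta|$. A general member is mapped birationally to a nondegenerate
curve of degree $\Theta^2$ in a projective space of dimension
$h^0(\Theta)-2$. Castelnuovo's bound \cite[III.2]{ACGH} implies
$2g\,(h^0(\Theta)-3)\leq(\Theta^2)^2$. Hence
\[
h^0(\Theta)-3\leq\frac{2E(j+1)^4\delta^2}{jew}
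\leq\frac{32E(j+1)^4}{j}\dim U\leq64(j+1)^3E\dim U .
\]
With \eqref{eq-theta} this again contradicts \eqref{eq-num}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-uni}]
The map $\varphi$ is generically finite. A general plane through a
general point contains no other point of the same fiber. So $\varphi$
maps a general plane birationally onto its image. The base points on
this plane are its intersections with the codimension two components of
the base locus, and they have the multiplicities of those components.
Apply Theorem \ref{thm-surf}(2).
\end{proof}

\section{Hilbert Functions of Rational Curves}\label{sec-hilb}

In this section and the next we fix $e\leq E$. Let
$\mc P\subset H^0(\PP^1,\OO(e))^N$ be the open set of tuples which have
no common zero and map $\PP^1$ birationally onto its image. Let
$M\subset\mc P$ be the subscheme defined by the $de+1$ equations
$F(f)=0$. Each component of $M$ has dimension at least
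\[
N(e+1)-(de+1)=\chi+4 .
\]
The tuples with a given image form a $\mathrm{GL}_2$-orbit of dimension
$4$.

We treat curves and pairs of curves together. Let $\nu\in\{1,2\}$, let
$C$ be the disjoint union of $\nu$ copies of $\PP^1$, and let $L$ be
$\OO(e)$ on each copy. Put $P_i=H^0(C,L^i)$, and write $P_i(-Z)$ for the
sections which vanish on an effective divisor $Z$. For
$f\in\mc P^\nu\subset P_1^N$, let $R_i=R_i(f)\subset P_i$ be the image
of $S_i$, and put
\[
\df(i)=\dim P_i/R_i .
\]
A \emph{generic point} of a component of $M^\nu$ is a complex point
whose transcendence degree over $\QQ(F)$ equals the dimension of the
component.

\subsection{A Rough Bound}

\begin{lem}\label{lem-one}
For every $f\in M$ and every $i$ we have $\df(i)\leq0.015\,me$.
\end{lem}

\begin{proof}
Regard $f$ as a family over a point, and put $\tau_i=\tau(R_i)$. This is
the Hilbert function of a general hyperplane section, which consists of
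$e$ points. Since $\dim R_j\leq je+1<72^j$, Theorem \ref{thm-key} gives
$\dim R_{d-7k}\leq3N\tau_j$.

Let $a=\lceil14N/m\rceil$ and $i_0=aj$, so that $i_0\leq0.015\,m$.
Suppose that $\tau_{i_0}<e$. Then $e\geq2$, so $\tau_j\geq2$. Uniform
position gives $\tau_{i+i'}\geq\min(e,\tau_i+\tau_{i'}-1)$
\cite[Chapter III]{ACGH}. Hence
\[
\tau_{i_0}\geq a(\tau_j-1)+1\geq7N\tau_j/m .
\]
By \eqref{eq-growth} we get
$\dim R_{d-7k}\geq(m/2-i_0)\tau_{i_0}>3N\tau_j$, a contradiction. So
$\tau_i=e$ for all $i\geq i_0$. Now \eqref{eq-growth} gives
$\df(i)\leq i_0e$ for all $i$.
\end{proof}

\begin{lem}\label{lem-two}
Suppose that $\chi>0$. If $f=(f',f'')$ is a generic point of a component
$M'\times M''$ of $M^2$, then $\df(i)\leq0.031\,me$ for all $i\geq j$.
\end{lem}

\begin{proof}
We claim that some $G\in S_j$ has $G(f')=0$ and $G(f'')\neq0$. The point
$f''$ is generic in $M''$ over $\QQ(F,f')$. So if the claim is false,
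every form of degree $j$ which vanishes on $f'$ vanishes on every member
of $M''$. Since $\dim M''>4$, some curve in $M''$ gives a family whose
image is a surface. For that family $\dim R_j\leq je+1<72^j$. This
contradicts Proposition \ref{prop-surf}.

Multiplication by $G$ shows that
\[
\dim R_i(f)\geq\dim R_i(f')+\dim R_{i-j}(f'').
\]
By Lemma \ref{lem-one}, $\df(i)\leq0.03\,me+je\leq0.031\,me$.
\end{proof}

\subsection{The Conductor}

For the rest of this section $f\in\mc P^\nu$ satisfies
\begin{equation}\label{eq-def}
\df(i)\leq0.031\,me\qquad\text{for all }i\geq j .
\end{equation}
Put $a=\lfloor d/2\rfloor$ and $b_0=0.062\,me$.

\begin{lem}\label{lem-cond}
There is an effective divisor $Z$ on $C$, of degree $b\leq b_0$, such
that $R_d\supset P_d(-Z)$, and such that the image of $R_a$ in
$H^0(Z,L^a)$ has codimension at least $b/2$.
\end{lem}

\begin{proof}
Say that $\lambda\in P_d^*$ is \emph{supported on} $Z$ if it vanishes on
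$P_d(-Z)$. If $\deg Z+\deg Z'\leq3b_0$, then
$P_d(-Z)+P_d(-Z')=P_d(-\min(Z,Z'))$, because $3b_0\leq de$. In that case
a functional supported on $Z$ and on $Z'$ is supported on $\min(Z,Z')$.

Let $\lambda\in R_d^\perp$. The pairing $\lambda(xy)$ on
$P_a\times P_{d-a}$ vanishes on $R_a\times R_{d-a}$. By \eqref{eq-def}
its kernel $V\subset P_a$ has codimension at most $b_0<ae$. So $V$ does
not vanish identically on any component of $C$, and its base divisor
$Z_V$ has degree at most $b_0$. Two coprime binary forms of degree $c$
generate all forms of degree at least $2c-1$. Hence
$VP_{d-a}=P_d(-Z_V)$, and $\lambda$ is supported on $Z_V$. Thus
$\lambda$ has a smallest support $Z_\lambda$ among divisors of degree at
most $b_0$.

Choose $\lambda\in R_d^\perp$ so that $Z=Z_\lambda$ has maximal degree
$b$. Let $\lambda'\in R_d^\perp$, and put
$Z'=\max(Z,Z_{\lambda'})$. A general linear combination of $\lambda$ and
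$\lambda'$ is supported on $Z'$, and on no proper subdivisor of $Z'$. So
its smallest support is $Z'$, and $Z'=Z$ by maximality. Thus all of
$R_d^\perp$ is supported on $Z$, which is the first assertion.

Choose $\ell\in S_1$ so that $\ell(f)$ has no zero on $Z$, and use it to
trivialize $L$ on $Z$. The pairing $\lambda(xy)$ on $\OO_Z$ is
nondegenerate, since its kernel is an ideal and $Z$ is the smallest
support. The image of $R_a$ is isotropic, because
$\ell(f)^{d-2a}R_a^2\subset R_d$. This gives the second assertion.
\end{proof}

\subsection{Curves with Many Moduli}

\begin{thm}\label{thm-normal}
Suppose that $f\in\mc P^\nu$ satisfies \eqref{eq-def}, and that
\[
\trdeg_\QQ\QQ(f)\geq N\dim P_1-\df(d)-\kappa
\]
for some $\kappa\geq0$. Then $R_d\supset P_d(-Z)$ for a divisor $Z$ of
degree at most $\kappa$. In particular $R_d=P_d$ if $\kappa=0$.
\end{thm}

\begin{proof}
Take $Z$ and $b$ from Lemma \ref{lem-cond}. We may assume that $b>0$.
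Note that $\df(d)\leq b$. Let $k_0$ be the field generated by the
coordinates of the points of $Z$. Its transcendence degree is at most
$b$. So
\[
T=\{Df:D\in\Der(\CC/k_0)\}\subset P_1^N
\]
has codimension at most $2b+\kappa$. For $0\leq i\leq n$ put
\[
T_i=\{A_i:A\in T,\ A_0=\dots=A_{i-1}=0\}\subset P_1 .
\]
The codimensions of the $T_i$ add up to that of $T$. Hence the set $J$
of indices for which $T_i$ has codimension at most
\[
\rho=2(2b+\kappa)/N
\]
has at least $N/2$ elements.

As $N/2\geq500j$, the space of forms of degree $j$ in the variables
indexed by $J$ has dimension at least $\frac N2\,500^{j-1}$. This
exceeds $0.062\,NE\geq b$. So there is such a form $Q_0\neq0$ for which
$Q_0(f)$ vanishes on $Z$. For $0\leq c<j$, let $i_c$ be the largest
index of a variable which occurs in $Q_c$, and put
$Q_{c+1}=\partial Q_c/\partial x_{i_c}$. Let $Z_0=Z$, and let $Z_{c+1}$
be the largest subdivisor of $Z_c$ on which $Q_{c+1}(f)$ vanishes. Since
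$Q_j$ is a nonzero constant, $Z_j=0$.

Choose $\ell,\ell'\in S_1$ so that $\ell(f)$ has no zero on $Z$ and no
zero in common with $\ell'(f)$. Trivialize $L$ on $Z$ by $\ell(f)$. Then
the image of $R_a$ in $\OO_Z$ contains that of $R_i$ for all $i\leq a$.
Let $\beta_c$ be the codimension of the image of $R_a$ in $\OO_{Z_c}$.
Thus $\beta_0\geq b/2$ and $\beta_j=0$. Put $\Delta_c=Z_c-Z_{c+1}$ and
$u_c=\lfloor\deg\Delta_c/e\rfloor$. We claim that
\begin{equation}\label{eq-layer}
\beta_c\leq\beta_{c+1}+(u_c+1)\rho .
\end{equation}

Let $A=Df\in T$ satisfy $A_i=0$ for $i<i_c$. Then
\[
D\bigl(Q_c(f)\bigr)=(DQ_c)(f)+A_{i_c}Q_{c+1}(f).
\]
The left side vanishes on $Z_c$, because $Q_c(f)$ does and $Z_c$ is
defined over $k_0$. So in $\OO_{Z_c}$ the space $Q_{c+1}(f)T_{i_c}$ lies
in the image of $R_{j-c}$. Since $j+u_c\leq0.063\,m\leq a$, the space
$Q_{c+1}(f)T_{i_c}R_{u_c}$ lies in the image of $R_a$. There is an exact
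sequence
\[
0\longrightarrow\OO_{\Delta_c}\xrightarrow{\ Q_{c+1}(f)\ }\OO_{Z_c}
\longrightarrow\OO_{Z_{c+1}}\longrightarrow0 .
\]
So $\beta_c-\beta_{c+1}$ is at most the codimension of the image of
$T_{i_c}R_{u_c}$ in $\OO_{\Delta_c}$. Now
\[
P_{u_c+1}=\sum_{v=0}^{u_c}\ell(f)^v\,\ell'(f)^{u_c-v}P_1 ,
\]
so $T_{i_c}R_{u_c}$ has codimension at most $(u_c+1)\rho$ in
$P_{u_c+1}$. Finally $P_{u_c+1}$ surjects onto $\OO_{\Delta_c}$, since
$(u_c+1)e>\deg\Delta_c$. This proves \eqref{eq-layer}.

Summing \eqref{eq-layer} over $c$ gives
\[
\frac b2\leq\Bigl(\frac be+j\Bigr)\rho\leq0.063\,N\rho
=0.252\,b+0.126\,\kappa .
\]
Therefore $b\leq\kappa$.
\end{proof}

\section{Dimension and Irreducibility}\label{sec-comp}

\begin{prop}\label{prop-gen}
Suppose that $\nu=1$, or that $\nu=2$ and $\chi>0$. Then $R_d=P_d$ at
every generic point $f$ of every component of $M^\nu$.
\end{prop}

\begin{proof}
Condition \eqref{eq-def} holds by Lemmas \ref{lem-one} and
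\ref{lem-two}. The component has dimension at least
$N\dim P_1-\dim P_d$, so
\[
\trdeg_\QQ\QQ(F,f)\geq\dim S_d+N\dim P_1-\dim P_d .
\]
But $F$ lies in a linear subspace of $S_d$ which is defined over
$\QQ(f)$ and has codimension $\dim R_d$. Hence
$\trdeg_\QQ\QQ(f)\geq N\dim P_1-\df(d)$. Apply Theorem \ref{thm-normal}
with $\kappa=0$.
\end{proof}

\begin{lem}\label{lem-exist}
If $\chi\geq0$, then $M$ is not empty.
\end{lem}

\begin{proof}
It is enough to find $f\in\mc P$ and $G\in S_d$ such that $G(f)=0$ and
$A\mapsto A\cdot\nabla G(f)$ maps $P_1^N$ onto $P_d$. For then the
projection from the incidence scheme to $S_d$ is smooth at $(G,f)$, and
so is dominant.

Let the nonzero coordinates of $f$ be the monomials $1$, $t^e$, and
$t^{2^i},t^{e-2^i}$ for $2^i\leq e$. There are at most $8j+4\leq N$ of
them. An integer between $0$ and $ie/2$ is the sum of at most $i/2$
copies of $e$ and at most $4j$ powers of $2$ which are less than $e$.
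With the symmetry $c\mapsto e-c$ of the exponents, this gives $R_i=P_i$
for $i\geq8j$. So $f$ is an embedding, and the ideal sheaf $\mc I$ of
its image is $p$-regular for $p=8j+1$. Hence there is a presentation
\[
\OO(-p-1)^{\oplus c}\longrightarrow H^0(\mc I(p))\otimes\OO(-p)
\longrightarrow\mc I\longrightarrow0 .
\]
Let $\mc N$ be the normal bundle of the curve. Restrict the presentation
to the curve and twist by $L^d$. Quotients of $(L^{d-p-1})^{\oplus c}$
have no $H^1$, so $H^0(\mc I(p))\otimes P_{d-p}$ surjects onto
$\operatorname{Hom}(\mc N,L^d)$. As $P_{d-p}=R_{d-p}$, every
homomorphism $\mc N\to L^d$ is induced by some $G\in H^0(\mc I(d))$.

Write $\mc N=\bigoplus\OO(a_i)$. Then $0\leq a_i\leq pe\leq de$, and
$\sum(a_i+1)=de+1+\chi$. So $\{0,\dots,de\}$ is a union of intervals
$\{c_i,\dots,c_i+a_i\}$. The homomorphism $(t^{c_i}):\mc N\to L^d$ is
surjective on global sections. Since $P_1^N$ surjects onto $H^0(\mc N)$,
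a form $G$ which induces it has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-curves}]
Let $I^\nu\subset S_d\times\mc P^\nu$ be the scheme of pairs $(G,f)$
with $G(f)=0$ and $R_d(f)=P_d$. It is a vector bundle over an open
subset of an affine space, and it is defined over $\QQ$. If it is not
empty, it is smooth and irreducible of dimension
$\dim S_d+\nu(\chi+4)$.

By generic smoothness, the fiber of $I^1$ over $F$ is empty or smooth of
pure dimension $\chi+4$. It consists of embeddings, and it is open and
dense in $M$ by Proposition \ref{prop-gen}. So $M$ is a local complete
intersection of pure dimension $\chi+4$. Being generically smooth, it is
reduced. The orbits in $M$ have dimension $4$, and (1) follows. The open
subscheme of embeddings in $M$ is smooth and surjective over $R_e(X)$,
with these orbits as fibers. With Lemma \ref{lem-exist} this proves the
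first sentence of (2).

Suppose that $\chi>0$. Let $f$ be a generic point of a component of
$M^2$. By Proposition \ref{prop-gen} the pair $(F,f)$ lies in $I^2$, and
its transcendence degree over $\QQ$ is $\dim I^2$. Any two such pairs
are therefore conjugate under an automorphism of $\CC$. So
$\operatorname{Aut}(\CC/\QQ(F))$ acts transitively on the components of
$M^2$. An automorphism can carry $M'\times M'$ to $M'\times M''$ only if
$M'=M''$. Hence $M$ and $R_e(X)$ are irreducible.

Finally suppose that $d\geq N$, and let $f\in M$ be any embedding. We
must show that $A\mapsto A\cdot\nabla F(f)$ maps $P_1^N$ onto $P_d$.
Applying derivations to $F(f)=0$ shows that the image contains $R_d$. If
$e\leq d$, then $R_d=P_d$, because an integral curve of degree $e$ is
$(e+1)$-regular \cite{GLP}. Let $e>d$. The count in Proposition
\ref{prop-gen}, starting from $\trdeg_\QQ\QQ(F,f)\geq\dim S_d$, gives
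\[
\trdeg_\QQ\QQ(f)\geq\dim R_d\geq N(e+1)-\df(d)-n .
\]
By Lemma \ref{lem-one} and Theorem \ref{thm-normal}, the image contains
$P_d(-Z)$ for some $Z$ of degree at most $n<e$. Now $P_1$ surjects onto
$H^0(Z,L)$, and $\nabla F(f)$ has no zero because $X$ is smooth. So the
image also surjects onto $H^0(Z,L^d)$, and it is all of $P_d$.
\end{proof}

\section{Calabi--Yau Hypersurfaces}\label{sec-cy}

We use bend-and-break in the form due to Miyaoka and Mori
\cite[Theorem II.5.8]{K}. Let $V$ be smooth and projective, let $H$ be
nef, and let $C\subset V$ be a curve with $-K_V\cdot C>0$. Then every
point of $C$ lies on a rational curve whose $H$-degree is at most
$2\dim V\,(H\cdot C)/(-K_V\cdot C)$.

\begin{proof}[Proof of Theorem \ref{thm-cy}]
The first assertion is a case of Theorem \ref{thm-curves}. Consider an
irreducible family of rational curves of degree $e$ whose dimension is
$n-4+x$, with $x\geq1$. Then $e>E$. Let $V$ be a resolution of the
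variety which the family sweeps out, and let $H$ be the pullback of the
hyperplane class. A general member lifts to a free curve $C$ on $V$.
Therefore $n-4+x\leq-K_V\cdot C+\dim V-3$, and so $-K_V\cdot C\geq x$.

By bend-and-break, $V$ has an irreducible covering family $\mc V$ of
rational curves of $H$-degree $e'$, where $1\leq e'\leq2ne/x$. After
shrinking $\mc V$, all its members are free and meet the open set on
which $V\to X$ is an embedding. It suffices to prove that $ne'>E$, for
this gives $x<2n^2e/E$. Suppose that $ne'\leq E$. There are two cases.

First suppose that at least two members of $\mc V$ pass through a
general point of $V$. Take a general member $C_0$, and attach members
different from $C_0$ at $n-1$ general points of it. This tree of free
curves deforms to a free rational curve \cite[II.7.6]{K}, of $H$-degree
$ne'$ and anticanonical degree at least $2n$. The general deformation
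maps birationally onto its image in $X$, because the image of $C_0$ has
multiplicity one in the limit cycle. So $X$ contains a family of
rational curves of degree $ne'\leq E$ whose dimension is at least
$2n+\dim V-3>n-4$. This contradicts Theorem \ref{thm-curves}.

Otherwise exactly one member passes through a general point. This
defines a rational map $V\dashrightarrow\mc V$, whose domain meets the
general curve $C$. Since $e>E\geq e'$, the curve $C$ is not a member of
$\mc V$, so the map is not constant on $C$. We obtain a family of
rational curves of degree $e'\leq E$ which has a rational base and
sweeps out a surface in $X$. This contradicts Theorem \ref{thm-surf}(1).
\end{proof}

\end{document}
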